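\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,esint}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\Delta}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\jk}{\langle k\rangle}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}

\title{Well-posedness in $BMO^{-1}$ for density-dependent incompressible fluids with critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}
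\begin{document}
\maketitle

\begin{abstract}
We study the incompressible Navier--Stokes system with variable density in $\R^N$, $N\ge2$. We prove existence and uniqueness in the Koch--Tataru class, globally for initial momenta small in $BMO^{-1}$ and locally for large momenta in the closure of test functions. The density is bounded above and below and may have large variations. It may be any such function in $\dot B^{N/p}_{p,r}$ with $p,r<\infty$ or with $p\le N$, or a $C^1$ patch with an arbitrary jump. The general condition is $\alpha+\theta>1$, where $\theta$ measures the mean oscillation of the density and $\alpha$ is the H\"older exponent of the pressure equation. Norm inflation occurs when $\alpha+\theta<1$, and in $\dot B^{N/p}_{p,\infty}$ for every $p>N$. For the unforced system, this removes from Haspot's theorem the extra regularity and the smallness of the density, as well as the gap between existence and uniqueness.
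\end{abstract}

\section{Introduction}
We consider a viscous incompressible fluid with variable density filling $\R^N$, $N\geq2$:
\begin{equation}\label{INS}
\begin{cases}
\p_t\rho+\dv(\rho u)=0,\\
\p_t(\rho u)+\dv(\rho u\otimes u)-\D u+\n\Pi=0,\\
\dv u=0,\\
(\rho,\rho u)_{|t=0}=(\rho_0,m_0).
\end{cases}
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the pressure $\Pi$. The initial momentum $m_0$, which is $\rho_0u_0$ when this product makes sense, matters only modulo gradients.

Finite energy weak solutions of (\ref{INS}) are treated in \cite{Li}, and the theory of unique strong solutions began with \cite{LS}. The system is invariant under
\begin{equation}\label{scal}
(\rho,u,\Pi)(t,x)\longmapsto(\rho,\lambda u,\lambda^2\Pi)(\lambda^2t,x_0+\lambda x),
\end{equation}
and one would like to solve it in spaces having the same invariance. For constant density this was done in $\dot B^{N/p-1}_{p,\infty}$ by Cannone, Meyer and Planchon \cite{CMP}, and in the larger space $BMO^{-1}$ by Koch and Tataru \cite{KT}.

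For variable density, Danchin \cite{Da03} and Abidi and Paicu \cite{AP} used Besov spaces with third index $1$, for which the flow is Lipschitz. Haspot \cite[Theorem 1]{Ha} allowed any finite third index. He takes $u_0\in B^{N/p_2-1}_{p_2,r}$ and $a_0=\rho_0^{-1}-1\in B^{N/p_1+\e}_{p_1,\infty}\cap L^\infty$, with $a_0$ small in the critical norm (unless $p_2=2$) and
$$\tfrac N{p_1}+\e<\tfrac N{p_2}+1,\qquad \tfrac N{p_2}-1\le\tfrac N{p_1},\qquad \tfrac1{p_1}+\tfrac1{p_2}>\tfrac1N .$$
He obtains local existence, and uniqueness if $\frac1{p_1}+\frac1{p_2}\ge\frac2N$.

Later work has concentrated on discontinuous densities. Small jumps are treated in \cite{DM,HPZ}. Large ones are treated in \cite{PZZ,Zh,DW,HSWZ} with $L^2$-based velocities. Hao, Shao, Wei, Zhang and Zhang \cite{HSWZZ} proved global existence in $\R^3$ when $\|\rho_0-1\|_{L^\infty}$ and $\|m_0\|_{\dot B^{3/p-1}_{p,\infty}}$ are small, $3<p<\infty$, with uniqueness for $p<6$. Danchin and Vasilyev \cite{DV} reached a subspace of $BMO^{-1}$ for densities close to $1$. The closest result to ours is due to Hu, Nguyen, Shao, Wei, Zhang and Zhang \cite{Hu}. In $\R^3$ they obtain local existence for $\rho_0\in C^1$ and $u_0\in L^2\cap VMO^{-1}$. They also obtain global existence if $\|\rho_0-1\|_{L^\infty}+\|u_0\|_{BMO^{-1}}$ is small in terms of $\|\rho_0\|_{C^2}+\|u_0\|_{L^2}$. Uniqueness is left open there.

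Our aim is to prove the Koch--Tataru theorem, including uniqueness, under assumptions that are all invariant under (\ref{scal}). Write $\tau_hf=f(\cdot+h)-f$. For some $\Lambda,K\ge1$ and $\alpha,\theta\in(0,1]$ we assume the following.
\begin{itemize}
\item[(H0)] $\Lambda^{-1}\le\rho_0\le\Lambda$.
\item[(H1)] $\big(\fint_{B(x,R)}|\tau_h\rho_0|^2\big)^{1/2}\le K(|h|/R)^\theta$ for all $x,h,R$.
\item[(H2)] If $q\in H^1(B(x,R))$ solves $\dv(\rho_0^{-1}\n q)=0$, then for $0<r\le R$,
$$\fint_{B(x,r)}|\n q|^2\le K^2(R/r)^{2-2\alpha}\fint_{B(x,R)}|\n q|^2 .$$
\end{itemize}
By the De Giorgi--Nash theorem and Caccioppoli's inequality, (H0) implies (H2) for some $\alpha=\alpha(N,\Lambda)>0$. For $T\in(0,\infty]$ and a fixed $p\in(N,\infty)$ we set
\begin{align*}
\|u\|_{X_T}&=\sup_{0<t<T}\sqrt t\,\|u(t)\|_{L^\infty}+\sup_{x,\ R^2\le T}\Big(R^{-N}\int_0^{R^2}\!\!\int_{B(x,R)}|u|^2\Big)^{1/2},\\
[m_0]_T&=\inf\big\{\|F\|_{BMO}+T^{\frac12-\frac N{2p}}\|f\|_{L^p}:\ m_0=\dv F+f\big\}.
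\end{align*}
For $T=\infty$ we require $f=0$, so that $[m_0]_\infty=\|m_0\|_{BMO^{-1}}$.

\begin{definition}
A weak solution on $[0,T)$ is a pair $(\rho,u)$ with $\Lambda^{-1}\le\rho\le\Lambda$, $\dv u=0$ and $u\in L^2_{loc}([0,T)\times\R^N)\cap L^1_{loc}([0,T);L^\infty)$, such that $\rho$ and $\rho^2$ solve the mass equation with data $\rho_0$ and $\rho_0^2$, and
\begin{equation}\label{weak}
\iint u\cdot(-\rho\phi_t-\D\phi)=\langle m_0,\phi(0)\rangle+\iint\rho u\otimes u:\n\phi
\end{equation}
for every divergence-free $\phi\in C_c^\infty([0,T)\times\R^N)$.
\end{definition}
The condition on $\rho^2$ is automatic if $\n u\in L^1_{loc}([0,T)\times\R^N)$, by \cite{DL}. Even for $\rho=1$, one has to exclude the parasitic solutions $u=c(t)$. We do so by asking that, for every finite $T'\le T$,
\begin{equation}\label{L}
\sup_x\|e^{r^2\D}u(\cdot,x)\|_{L^2(0,T')}=O(r^{-\sigma})\quad\text{as }r\to\infty .
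\end{equation}
We can now state the main result, where $\dot u=u_t+u\cdot\n u$.

\begin{theorem}\label{th1}
Assume (H0)--(H2) with $\alpha+\theta>1$. Fix $p>N$ and $\sigma$ with $1-\alpha<\sigma<\min(\theta,N/p)$. There are $\e_0,\e_1,C>0$, depending only on $N,\Lambda,K,\alpha,\theta,p,\sigma$, with the following property. If $T\in(0,\infty]$ and $[m_0]_T\le\e_0$, then (\ref{INS}) has a weak solution on $[0,T)$ which satisfies (\ref{L}) and
\begin{equation}\label{main}
\|u\|_{X_T}+\sup_{0<t<T}\big(t\|\n u\|_{L^\infty}+t^{3/2}\|\dot u\|_{L^\infty}+t^2\|\n\dot u\|_{L^\infty}\big)\le C[m_0]_T .
\end{equation}
It is the only weak solution satisfying (\ref{L}) and $\|u\|_{X_T}\le\e_1$.
\end{theorem}

\begin{remark}
The solution is global if $\|m_0\|_{BMO^{-1}}\le\e_0$. If $m_0$ is any limit of test functions in $BMO^{-1}$, then $[m_0]_T\to0$ as $T\to0$, and we get a local solution. The energy may be infinite.
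\end{remark}

The hypotheses hold for the following densities, with no smallness condition.

\begin{theorem}\label{th2}
Let $\rho_0$ satisfy (H0) and one of the following conditions:
\begin{itemize}
\item[(a)] $\rho_0\in\dot B^{N/p_1}_{p_1,r_1}$ with $1\le p_1,r_1<\infty$;
\item[(b)] $\rho_0\in\dot B^{N/p_1}_{p_1,\infty}$ with $1\le p_1\le N$;
\item[(c)] $\rho_0=\rho_+{\bf 1}_\Omega+\rho_-{\bf 1}_{\R^N\setminus\Omega}$, where $\rho_\pm$ are constants and $\Omega$ is a bounded $C^1$ domain.
\end{itemize}
Then Theorem \ref{th1} applies. In cases (a) and (c), every $p\in(N,\infty)$ is allowed. If $p_1<N$ in (a) or (b), then $\|\rho_0u_0\|_{BMO^{-1}}\le C(\rho_0)\|u_0\|_{BMO^{-1}}$, so smallness may be imposed on the velocity instead.
\end{theorem}

In the setting of \cite{Ha} we obtain the next statement, in which $\widetilde L^s_T$ denotes the Chemin--Lerner spaces \cite{BCD}.

\begin{theorem}\label{th3}
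Let $1\le p_1,p_2,r_1,r_2<\infty$ and $\frac1{p_1}+\frac1{p_2}>\frac1N$. Let $a_0=\rho_0^{-1}-1\in B^{N/p_1}_{p_1,r_1}\cap L^\infty$ with $\inf(1+a_0)>0$, and let $u_0\in B^{N/p_2-1}_{p_2,r_2}$ be divergence-free. Then Theorem \ref{th1} applies to $m_0=\rho_0u_0$ for some $T>0$. Every weak solution with these data and with
\begin{equation}\label{CL}
u\in\widetilde L^\infty_{T'}(B^{N/p_2-1}_{p_2,r_2})\cap\widetilde L^1_{T'}(B^{N/p_2+1}_{p_2,r_2})\quad\text{for some }T'>0
\end{equation}
coincides with that solution for small times. In particular, without force, weak solutions in the class of \cite[Theorem 1]{Ha} are unique in the whole range $\frac1{p_1}+\frac1{p_2}>\frac1N$.
\end{theorem}

Finally, the condition $\alpha+\theta>1$ cannot be lowered.

\begin{theorem}\label{th4}
Let $\alpha,\theta>0$ with $\alpha+\theta<1$. There is a density $\rho_0\in C_b^\infty\cap\dot B^{\theta}_{N/\theta,\infty}$ satisfying (H0)--(H2) with the following property. For every finite $T>0$ there are $F^j\in C_c^\infty$ with $\|F^j\|_{L^\infty}\to0$, such that the smooth finite energy solutions with data $(\rho_0,\dv F^j)$ satisfy $\|u^j\|_{X_T}\to\infty$. (The norm is understood to be infinite if the solution breaks down before $T$.)
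\end{theorem}

\begin{remark}
Let $p_1<\infty$. By Theorems \ref{th2} and \ref{th4}, the Koch--Tataru bound holds for all densities in $\dot B^{N/p_1}_{p_1,r_1}$ satisfying (H0) if and only if $r_1<\infty$ or $p_1\le N$.
\end{remark}

\begin{remark}
The case $\alpha+\theta=1$ is left open. Unlike \cite{Ha}, we have no external force, and we do not propagate Besov norms. Condition (H1) also restricts the density at infinity, so it does not cover every bounded $C^1$ density, which \cite{Hu} can treat by using the finite energy.
\end{remark}

The key is an estimate for the adjoint of the momentum equation. Its solution decays only like $|x|^{-N+1-\alpha}$, which is not integrable. We show that its \emph{oscillation} gains the factor $|x|^{-\theta}$, which is exactly what the pairing with $BMO$ requires. No regularity of $\rho(t)$ below the scale $\sqrt t$ is used.

Several tools are borrowed. The space $X_T$ comes from \cite{KT}, uniqueness by duality from \cite{LM}, and time-weighted material derivatives from \cite{PZZ}. The use of the momentum as datum follows \cite{Li,HSWZZ}. The negative norm estimate on the difference of two densities is in the spirit of \cite{DW,HSWZ}. The comparison argument in the appendix is that of \cite{AL,CP}.

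Section \ref{s2} fixes the notation. Sections \ref{s3} and \ref{s4} deal with the linear momentum and mass equations. Existence and uniqueness in Theorem \ref{th1} are proved in Sections \ref{s5} and \ref{s6}, and the other theorems in Sections \ref{s7} and \ref{s8}. The elliptic estimates are gathered in an appendix.

\section{Functional spaces}\label{s2}
We write $A\lesssim B$ if $A\le CB$, with $C$ depending only on the parameters of Theorem \ref{th1}. By (\ref{scal}), most estimates need only be proved on $I=(0,1)$. A norm without subscript is that of $L^2(I\times\R^N)$.

For $k\in\mathbb Z^N$ let $Q_k=k+[0,1)^N$, $B_k=B(k,10N)$ and $\jk=1+|k|$. Let $\eta_k=\eta(\cdot-k)$ be a smooth partition of unity with $\eta_k$ supported in $B(k,N)$. Set
$$|f|_k=\|f\|_{L^2(I\times B_k)},\qquad\|f\|_\U=\sup_k|f|_k,\qquad\|f\|_{\W_\gamma}=\sum_k\jk^\gamma|f|_k .$$
Replacing $B_k$ by $Q_k$ gives equivalent norms. Convolution with a Schwartz function is bounded on $\W_\gamma$.

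Fix a radial $\varphi\in C_c^\infty(B(0,1))$ with $\varphi\ge0$ and $\int\varphi=1$. Let $P_R$ be convolution with $R^{-N}\varphi(\cdot/R)$, and $P=P_1$. Let $\Gamma_R$ be the image under $1-P_R$ of the fundamental solution of $-\D$, and $\Gamma=\Gamma_1$. Then $1-P_R=-\D\Gamma_R*$. By the mean value property, $\Gamma_R$ is supported in $B(0,R)$. Convolution with $\n^2\Gamma_R$ is bounded on $L^2$ and $|\n^2\Gamma_R(x)|\lesssim|x|^{-N}$, uniformly in $R$. Moreover
\begin{equation}\label{S}
P\D=\mathcal S(1-P),
\end{equation}
where $\mathcal S$ has the Schwartz symbol $-|\xi|^2\hat\varphi/(1-\hat\varphi)$. We measure oscillations by
$$[f]_\gamma=\|(1-P)f\|_{\W_\gamma}+\|\n Pf\|_{\W_\gamma}.$$
Since $\n Pf=P\n Pf+\n P(1-P)f$, we have
\begin{equation}\label{low}
\sum_k\jk^\gamma\|\n Pf\|_{L^2(I;W^{1,\infty}(B_k))}\lesssim[f]_\gamma .
\end{equation}

Let $E$ be the space with norm $\|f\|_E=\|f\|+\|f_t\|+\|\n^2f\|$. Let $\|u\|_\M$ be the best constant in $\||u|\n f\|\le C\|f\|_E$, and set $\|u\|_Y=\|u\|_\M+\|u\|_{L^1(I;L^\infty)}$. Clearly $\|u\|_\U\lesssim\|u\|_\M$.

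\begin{lemma}\label{lE}
Let $f\in E$ and $v=e^{t\D}f(0)$. Then $\|v\|_E+\|\sqrt t\,\n v_t\|\lesssim\|f(0)\|_{H^1}\lesssim\|f\|_E$. If $f(0)=0$, then $\|f/t\|+\|\n f/\sqrt t\|\lesssim\|f\|_E$. Finally, $\|u\|_Y\lesssim\|u\|_{X_1}$.
\end{lemma}
\pf The first claim follows from Plancherel's formula and the trace theorem. The second follows from Hardy's inequality and $\|\n f(t)\|_{L^2}^2\le\|f(t)\|_{L^2}\|\D f(t)\|_{L^2}$. For the third, Carleson's embedding theorem \cite[Ch.~II]{St} gives $\||u|\,e^{t\D}h\|\lesssim\|u\|_{X_1}\|h\|_{L^2}$. We apply this to $h=\n f(0)$, and we use $|u|\le\|u\|_{X_1}/\sqrt t$ and the second claim for $f-v$. \eop

\section{Estimates for the parabolic system with variable density}\label{s3}
In this section $\rho$ is a measurable function on $I\times\R^N$ with $\Lambda^{-1}\le\rho\le\Lambda$ and
\begin{equation}\label{T}
\|\rho(t)-c\|_{L^2(B(x,R))}\le\|\rho_0-c\|_{L^2(B(x,R+1))}\quad\text{for all }t,x,R,c .
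\end{equation}
We study the backward problem
\begin{equation}\label{dual}
-\rho\phi_t-\D\phi+\n q=g,\qquad\dv\phi=0,\qquad\phi(1)=0 .
\end{equation}
Multiplying by $\phi_t$ gives $\|\phi\|_E+\|\n q\|\lesssim\|g\|$. By the method of continuity, starting from $\rho=1$, there is thus a unique solution $\phi\in E$ for each $g\in L^2$.

Let $c_k$ be the mean of $\rho_0$ on $B(k,10N+1)$, and let $o_k$ be the $L^2$ norm of $\rho_0-c_k$ on that ball. By (\ref{T}) and (H1),
\begin{equation}\label{osc}
\sup_t\|\rho(t)-c_k\|_{L^2(B_k)}\le o_k,\qquad\sum_{|k-x|\le R}o_k^2\lesssim R^{N-2\theta}\quad(R\ge1).
\end{equation}
Fix $\delta$ and $\gamma>0$ with $1-\alpha<\delta<\sigma<\theta-2\gamma$. Put $\beta=N-2\delta$, so that $0<\beta<N-2+2\alpha$. For $r\ge1$ let
$$\tn f_r=r^\delta\|(r+|x|)^{\beta/2}f\| .$$
On the region $\jx\sim R$, the $L^2$ norm of $f$ is $\lesssim R^{-N/2}\min\{(R/r)^{N/2},(R/r)^\delta\}\tn f_r$. Summing over dyadic $R$ with H\"older's inequality and (\ref{osc}), we get
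\begin{equation}\label{sum}
\sum_k\jk^{2\gamma}(o_k+\jk^{-1})|f|_k\lesssim r^{2\gamma-\theta}\tn f_r,\qquad\|f\|_{L^2(I;L^{p'})}\lesssim r^{-N/p}\tn f_r .
\end{equation}
Our norm on test functions is
$$\|\phi\|_\T=\|\n^2\phi\|_{\W_\gamma}+[\phi_t]_\gamma+\sum_k\jk^\gamma o_k|\phi_t|_k .$$

\begin{proposition}\label{pdual}
For every $r\ge1$, the solution of (\ref{dual}) satisfies
\begin{align}
\tn{(\phi,\n\phi,\n^2\phi,\phi_t,\n q)}_r&\lesssim\tn g_r,\label{d1}\\
\|\phi\|_\T&\lesssim r^{2\gamma-\theta}\tn g_r+[g]_{2\gamma}.\label{d2}
\end{align}
In particular, if $g$ is supported in $I\times B_0$, then for $r=1$ both left-hand sides are $\lesssim\|g\|$.
\end{proposition}
\pf Put $z=-\phi_t$, so that $\phi(t)=\int_t^1z$.

\emph{Step 1: weighted estimate.} Let $R_0=Lr$, with $L\geq1$ to be chosen, and for $n\in\mathbb N$ let
\begin{equation}\label{om}
\omega=\big(R_0+\min(|x|,2^nR_0)\big)^\beta .
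\end{equation}
Write $\|f\|_\omega=\|\omega^{1/2}f\|$ and $Z=\|z\|_\omega+\|g\|_\omega<\infty$. We have $|\n\omega|\lesssim\omega/R_0$, and $\omega$ is an $A_2$ weight uniformly in $R_0$ and $n$. Since $\D\phi$ is the Leray projection of $\rho z-g$, weighted Calder\'on--Zygmund estimates \cite[Ch.~V]{St} and interpolation on unit cubes give
$$\|(\phi,\n\phi,\n^2\phi,\n q)\|_\omega\lesssim Z .$$
Multiplying (\ref{dual}) by $\omega z$, we find
$$\|z\|_\omega^2\lesssim\|g\|_\omega Z+R_0^{-1}Z^2+\Big|\iint\omega z\cdot\n q\Big| .$$
At each time, let $J=\rho_0^{-1}\n\zeta\in L^2$ solve $\dv J=\dv(\omega z)=z\cdot\n\omega$. Then $\omega z-J$ is divergence-free and $\int\rho_0J\cdot z=0$. Hence
$$\int\omega z\cdot\n q=\int J\cdot\n q=\int J\cdot\big(g+\D\phi-(\rho-\rho_0)z\big).$$
By Lemma \ref{lproj}, $\|J\|_{1/\omega}\lesssim\|z\|_\omega$. Also $R_0\|\dv J\|_{1/\omega}\lesssim\|z\|_\omega$. On balls of radius comparable to $R_0$, the weight is comparable to a constant, and (\ref{osc}) gives $\fint|\rho-\rho_0|^2\lesssim R_0^{-2\theta}$. We apply Lemma \ref{lloc} on such balls and sum. With $s=\sqrt{R_0}$ and some $\nu\in(0,\frac12]$, this gives
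$$\|(\rho-\rho_0)J\|_{1/\omega}+\|J-P_sJ\|_{1/\omega}+\|\n P_sJ\|_{1/\omega}\lesssim R_0^{-\nu}Z .$$
Now $\int J\cdot\D\phi=\int(J-P_sJ)\cdot\D\phi-\int\n P_sJ:\n\phi$. Therefore $\|z\|_\omega^2\lesssim\|g\|_\omega Z+R_0^{-\nu}Z^2$. We fix $L$ large and let $n\to\infty$, which proves (\ref{d1}).

\emph{Step 2: high frequencies.} Let $\mathcal R$ be the right-hand side of (\ref{d2}), and let $s_k=o_k|z|_k+|(1-P)g|_k+|\n Pg|_k$. By (\ref{sum}) and (\ref{d1}), $\sum\jk^{2\gamma}s_k\lesssim\mathcal R$. The functions $(\psi,y,\pi)=(1-P)(\phi,z,q)$ satisfy
\begin{equation}\label{high}
\rho y-\D\psi+\n\pi=(1-P)g+P(\rho z)-\rho Pz .
\end{equation}
In the commutator we may replace $\rho$ by $\rho-c_k$. So the right-hand side has norm $\lesssim s_k$ in $L^2(I\times Q_k)$. Next, $\pi=\Gamma*\dv(\rho z-g)$, where
$$\dv(\rho z-g)=\dv\big((\rho-c_k)y+(\rho-c_k)Pz-(1-P)g\big)-\dv Pg .$$
Since $\Gamma$ is supported in the unit ball,
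\begin{equation}\label{pi}
\|(\pi,\n\pi)\|_{L^2(I\times Q_k)}\lesssim|y|_k+s_k .
\end{equation}
Multiply (\ref{high}) by $\varpi y$, where $\varpi=e^{-\kappa|x-l|}$, $l\in\mathbb Z^N$ and $0<\kappa<1$. Integrating over $(t,1)$, we get
$$\|y\|_\varpi^2+\sup_t\int\varpi|\n\psi|^2\lesssim\Big(\sum_ke^{-\kappa|k-l|}s_k^2\Big)^{1/2}\|y\|_\varpi+\kappa\big(\|\n\psi\|_\varpi+\|\pi\|_\varpi\big)\|y\|_\varpi .$$
By (\ref{pi}), the last term can be absorbed for a small fixed $\kappa$. Thus $|y|_l\lesssim\sum_ke^{-\kappa|k-l|/2}s_k$, and $\|y\|_{\W_{2\gamma}}\lesssim\mathcal R$. The same bound follows for $\psi=\int_t^1y$, for $\n\pi$ by (\ref{pi}), for $\D\psi$ by (\ref{high}), and for $\n^2\psi$ by interior regularity.

\emph{Step 3: low frequencies.} Let $V=Pz$, and let $\curl V$ be the matrix $\p_iV^j-\p_jV^i$. By (\ref{dual}) and (\ref{S}),
$$c_k\curl V=\curl Pg+\curl\mathcal S\psi-\curl P((\rho-c_k)z).$$
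Using this identity on $Q_k$, we get $\|\curl V\|_{\W_{2\gamma}}\lesssim\mathcal R$. Since $\dv V=0$, we have $V=P_{R/4}V-\Gamma_{R/4}*\dv\curl V$. The bounds on $\n^2\Gamma_{R/4}$ give, for dyadic $R\geq1$,
$$\sum_{R\le\jk<2R}|\n V|_k\lesssim\log(2R)\sum_{\jk\sim R}|\curl V|_k+R^{-1}\sum_{\jk\sim R}|z|_k .$$
We multiply by $R^\gamma$, sum, and use (\ref{sum}). This gives $\|\n Pz\|_{\W_\gamma}\lesssim\mathcal R$, hence $[z]_\gamma\lesssim\mathcal R$. Finally, $\n^2P\phi=\int_t^1\n^2Pz$ is bounded by (\ref{low}). \eop

\begin{lemma}\label{ltest}
Let $\phi\in E$ with $\phi(1)=0$, and let $\psi=(1-P)\phi$. Then
\begin{gather}
\sum_k\jk^\gamma\Big(\|\eta_k\psi\|_E+\|\n P\phi\|_{L^\infty(I;W^{1,\infty}(B_k))}+\|\n\phi(0)\|_{L^2(Q_k)}\Big)\lesssim\|\phi\|_\T,\label{t1}\\
\|\n\phi\|_{\W_\gamma}\lesssim\|\phi\|_\T,\qquad\||u|\n\phi\|_{\W_\gamma}\lesssim\|u\|_\M\|\phi\|_\T .\label{t2}
\end{gather}
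If $H$ and $h=\dv H$ belong to $L^2$, then
\begin{equation}\label{t3}
\Big|\iint h\cdot\rho\phi_t\Big|\lesssim(\|H\|_\U+\|h\|_\U)\|\phi\|_\T .
\end{equation}
\end{lemma}
\pf Estimate (\ref{t1}) follows from the definition of the norm, (\ref{low}), integration in time and Lemma \ref{lE}. It implies (\ref{t2}), because $\n\phi=\sum\n(\eta_k\psi)+\n P\phi$. For (\ref{t3}), let $\bar\rho=P\rho_0$ and write
$$\rho\phi_t=\rho\psi_t+(\rho-\bar\rho)P\phi_t+\bar\rho P\phi_t .$$
We have $\|\rho-\bar\rho\|_{L^2(Q_k)}+\|\n\bar\rho\|_{L^\infty(Q_k)}\lesssim o_k$. So the first two terms, and the gradient of the third, have norm $\lesssim\|\phi\|_\T$ in $\W_\gamma$. It remains to integrate the third by parts. \eop

\section{The mass equation}\label{s4}
\begin{lemma}\label{lT}
A weak solution on $[0,1)$ with $\|u\|_{L^1(I;L^\infty)}\le1$ satisfies (\ref{T}). Moreover $\rho(t)\to\rho_0$ in $L^2_{loc}$ as $t\to0$.
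\end{lemma}
\pf The nonnegative function $(\rho-c)^2$ solves the mass equation. Testing it with $\zeta(|\cdot-x|+\int_0^t\|u\|_{L^\infty})$, where $\zeta$ is nonincreasing and approximates ${\bf 1}_{[0,R+1]}$, gives (\ref{T}). The convergence follows from the weak continuity in time of $\rho$ and $\rho^2$. \eop

\begin{lemma}\label{ldiff}
Let $(\rho,u)$ and $(\tilde\rho,\tilde u)$ be two solutions as in Lemma \ref{lT}, with the same initial density. Assume that $t\|\n u\|_{L^\infty}\le\frac14$, $\|u\|_{X_1}<\infty$ and $w=\tilde u-u\in\U$. Set $\varrho=\tilde\rho-\rho$. There are functions $\mu_k$ with $\|\mu_k\|_{L^2(I)}\lesssim\|w\|_\U$ such that, for all $f\in H^1$ supported in $B(k,5N)$,
\begin{equation}\label{dr}
\Big|\int\varrho(t)f\Big|\lesssim t\mu_k(t)\min\big(\|\n f\|_{L^2},\ o_k\|\n f\|_{L^\infty}\big).
\end{equation}
\end{lemma}
\pf We have
\begin{equation}\label{eqr}
\p_t\varrho+\dv(\varrho u)=-\dv(\tilde\rho w).
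\end{equation}
For $0<s\le t$ let $f^s=f\circ X_{s\to t}$, where $X$ is the flow of $u$. This flow preserves measure, $f^s$ is supported in $B_k$, and $|\n f^s|\le(t/s)^{1/4}|\n f|\circ X_{s\to t}$. By Lemma \ref{lT}, $\int\varrho(s)f^s\to0$ as $s\to0$. Since $\dv w=0$, equation (\ref{eqr}) gives
$$\int\varrho(t)f=\int_0^t\!\!\int(\tilde\rho-c_k)\,w\cdot\n f^s\,dx\,ds .$$
By (\ref{osc}), estimate (\ref{dr}) holds with $\mu_k(t)=t^{-1}\int_0^t(t/s)^{1/4}\|w(s)\|_{L^2(B_k)}ds$. Hardy's inequality bounds $\mu_k$ in $L^2(I)$, because $\frac14<\frac12$. \eop

\section{Proof of the existence in Theorem \ref{th1}}\label{s5}
We smooth the data, prove uniform bounds, and pass to the limit.

\subsubsection*{Approximate solutions}
Let $\rho_0^n=P_{1/n}\rho_0$. It satisfies (H0) and (H1) with the same constants. On balls of radius at least $L/n$, it is within $O(L^{-\theta})$ of $\rho_0$ in $L^2$ mean. On balls of radius at most $1/(Ln)$, it is within $O(1/L)$ of a constant. By Lemma \ref{lcomp}, it satisfies (H2) uniformly in $n$, with an exponent $\alpha'\in(1-\delta,\alpha)$. Hence Section \ref{s3} applies to $\rho_0^n$ with uniform constants.

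Put $\e=[m_0]_T$ and choose a nearly optimal decomposition $m_0=\dv F+f$. Take $F^n,f^n\in C_c^\infty$ such that $F^n\to F$ in $L^2_{loc}$, $f^n\to f$ in $L^p$, $\|F^n\|_{BMO}\lesssim\|F\|_{BMO}$ and $\|f^n\|_{L^p}\le\|f\|_{L^p}$. To get $F^n$, truncate the entries of $F$ at height $n$, multiply by a logarithmic cut-off of $BMO$ norm at most $\|F\|_{BMO}/n$, and mollify. Let $m_0^n=\dv F^n+f^n$. Let $u_0^n\in H^\infty$ be the divergence-free field for which $\rho_0^nu_0^n-m_0^n$ is a gradient.

For such smooth data, the classical $H^s$ energy method gives a solution with $a=\rho^n-\rho_0^n$, $u^n$ and $\n\Pi^n$ in $C^\infty([0,T_n);H^\infty)$. (See \cite{Da06}; here the background $\rho_0^n\in C_b^\infty$ replaces a constant.) We recall the estimate, since it gives the continuation criterion, and we drop the index $n$ on the solution. Apply derivatives $\p^l$ of order $l\le s$ to the momentum equation, multiply by $\p^lu_t$, and use
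$$\|[\p^l,\rho]u_t\|_{L^2}\le C_n(1+\|\n\rho\|_{L^\infty})\|u_t\|_{H^{l-1}}+C\|a\|_{H^l}\|u_t\|_{L^\infty}.$$
Add these estimates with decreasing weights, together with the $H^s$ estimate for $a_t+u\cdot\n a=-u\cdot\n\rho_0^n$. The result is a linear Gr\"onwall inequality for $\|u\|_{H^{s+1}}^2+\|a\|_{H^s}^2$, with a coefficient controlled by the sup norms of $u,\n u,u_t,\n\rho$. The last of these is controlled by $\int\|\n u\|_{L^\infty}dt$. So the solution continues as long as $u$, $\n u$ and $u_t$ stay bounded.

\subsubsection*{Equations for the material derivatives}
Let $D=\p_t+u\cdot\n$, $u_j=D^ju$ and $\xi_j=\n D^j\Pi$. A \emph{term of order $j$} is a finite linear combination of products of at least two components of $u_i$, $\n u_i$, $\n^2u_i$, $\xi_i$, subject to two rules: the indices $i$ in a product add up to at most $j-1$, and at most one factor is of the form $\n^2u_i$ or $\xi_i$. Since $D\p_i=\p_iD-\p_iu\cdot\n$, the operator $D$ maps terms of order $j$ to terms of order $j+1$. We claim that
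\begin{gather}
\rho u_{j+1}+\xi_j-\D u_j=G_j=\dv S_j,\label{e1}\\
u_j=w_j+h_j,\qquad\dv w_j=0,\qquad h_j=\dv H_j,\label{e2}
\end{gather}
where $G_j$, $S_j$, $h_j$, $H_j$, $\dv u_j$ and $\n\dv u_j$ are of order $j$. All of these vanish for $j=0$.

The induction uses the identity $D\dv S=\dv(DS-S\cdot\n u)$. Applying $D$ to (\ref{e1}) gives
$$G_{j+1}=DG_j+[D,\D]u_j+{}^t\n u\,\xi_j .$$
Here $[D,\D]u_j$ is the divergence of a bilinear expression in $\n u$ and $\n u_j$. As $\xi_j$ is a gradient, ${}^t\n u\,\xi_j=\n(u\cdot\xi_j)-\dv(u\otimes\xi_j)$. This proves (\ref{e1}). For (\ref{e2}), take $w_{j+1}=Dw_j-w_j\cdot\n u$ and $h_{j+1}=Dh_j+\dv(w_j\otimes u)$; note that $h_j$ involves only the $u_i$ and $\n u_i$. Finally, $\dv u_{j+1}=D\dv u_j+\p_iu^l\p_lu_j^i$ involves only the $\n u_i$.

\subsubsection*{Uniform bounds}
Let $d=2N+4$, and for $0\le j<d$ define
$$\frac1{p_j}=\max\Big(\frac12-\frac{d-1-j}N,\ \frac1{2N}\Big).$$
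In this section $p_j$ has this meaning only. We have $p_{d-1}=2$, and $p_j=2N$ for $j\le d/2+1$. Locally, $W^{2,p_{j+1}}\subset L^{p_j}$. Set $I'=(\frac12,1)$, $B=B(0,1)$ and $Z_j(t)=\|u_j\|_{W^{2,p_j}(B)}+\|\xi_j\|_{L^{p_j}(B)}$. For $T'<\min(T,T_n)$ let
$$\NN=\|u\|_{X_{T'}}+\sup\Big(\|u_d\|_{L^2(I'\times B)}+\sum_{j<d}\|Z_j\|_{L^2(I')}+\sum_{j\le d/2}\|Z_j\|_{L^\infty(I')}\Big).$$
The supremum is over all rescalings (\ref{scal}) with $\lambda^2\le T'$. By a covering argument, $\NN$ also controls these norms on $(\frac14,1)$ and on any ball of fixed radius. We prove that
\begin{equation}\label{boot}
\NN\le\tfrac12\quad\Longrightarrow\quad\NN\lesssim\e+\NN^2 .
\end{equation}
Fix a rescaling. By Lemma \ref{lT}, condition (\ref{T}) holds.

\emph{Products.} A term of order $j$, $1\le j\le d$, has norm $\lesssim\NN^2$ in $L^2(\frac14,1;L^{p_{j-1}})$ on unit balls. Indeed, in each product all the factors except one with the highest index have index at most $d/2$. Such factors are bounded if they are of the form $u_i$ or $\n u_i$, and lie in $L^\infty_tL^{2N}$ otherwise. If the highest factor is $\n^2u_i$ or $\xi_i$, it lies in $L^2_tL^{p_{j-1}}$ and the others are bounded. If not, it lies in $L^2_tW^{1,p_{j-1}}$, and we use $W^{1,s}\cdot L^{2N}\subset L^s$ for $2\le s\le2N$.

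\emph{The velocity.} Let $\phi$ solve (\ref{dual}). Since the solution is smooth with finite energy, (\ref{weak}) holds for $\phi$:
\begin{equation}\label{id}
\iint u\cdot g=\langle m_0^n,\phi(0)\rangle+\iint\rho u\otimes u:\n\phi .
\end{equation}
If $\tn g_r+[g]_{2\gamma}<\infty$, then $\n\phi(0)\in L^1$ by (\ref{t1}). Its integral is zero, because $\int_{|x|\sim R}|\phi(0)|=O(R^\delta)=o(R)$. So we may subtract from $F^n$ its mean on $Q_0$, after which $\|F^n\|_{L^2(Q_k)}\lesssim\e\log(1+\jk)$. Proposition \ref{pdual}, Lemmas \ref{lE} and \ref{ltest}, and (\ref{sum}) now give
\begin{equation}\label{ug}
\Big|\iint u\cdot g\Big|\lesssim(\e+\NN^2)\big(r^{-\sigma}\tn g_r+[g]_{2\gamma}\big).
\end{equation}
With $r=1$ and $g$ supported in $I\times B$, this gives $\|u\|_{L^2(I\times B)}\lesssim\e+\NN^2$. The Carleson part of $\|u\|_{X_{T'}}$ is thus bounded as required.

\emph{The material derivatives in $L^2$.} Let $1\le j\le d$. Let $\chi(t)$ be smooth, zero for $t\le\frac14$ and equal to $1$ on $I'$. Let $g$ be supported in $I'\times B$ with $\|g\|=1$. We have $\rho u_{j+1}=\p_t(\rho u_j)+\dv(\rho u\otimes u_j)$. Testing (\ref{e1}) with $\chi\phi$ and using (\ref{e2}), we get
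$$\iint w_j\cdot g=\iint\chi'\rho u_j\cdot\phi+\iint\chi(\rho u\otimes u_j-S_j):\n\phi+\iint\chi h_j\cdot(\rho\phi_t+\D\phi).$$
By Lemma \ref{ltest}, the last two integrals are $O(\NN^2)$. For the first one, (\ref{e1}) at order $j-1$ gives
$$\int\rho u_j\cdot\phi=\int u_{j-1}\cdot\D\phi-\int S_{j-1}:\n\phi .$$
So if $a_j$ is the supremum of $\|u_j\|_{L^2(I'\times B)}$ over all rescalings, then $a_j\lesssim a_{j-1}+\NN^2$. Hence $a_j\lesssim\e+\NN^2$ for all $j\le d$.

\emph{Space regularity.} If $-\D v+\n\pi=G$ in $2B$ and $2\le s<\infty$, then
$$\|v\|_{W^{2,s}(B)}+\|\n\pi\|_{L^s(B)}\lesssim\|G\|_{L^s(2B)}+\|\dv v\|_{W^{1,s}(2B)}+\|v\|_{L^2(2B)}.$$
Indeed, after subtracting a whole-space solution with truncated data, $v$ is biharmonic. We apply this to (\ref{e1}) with $s=p_j$, for $j=d-1,d-2,\dots,0$ in turn. This gives $\|Z_j\|_{L^2(I')}\lesssim\e+\NN^2$.

\emph{Bounds at each time.} Let $j\le d/2$, and let $v$ be one of $u_j,\n u_j,\n^2u_j,\xi_j$. Then $Dv$ is the same quantity with index $j+1$, plus a term of order $j+1$. The flow preserves measure and moves points by at most $1$. Therefore
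$$\|v\|_{L^\infty(I';L^{2N}(B))}\lesssim\|v\|_{L^2(I';L^{2N}(2B))}+\|Dv\|_{L^2(I';L^{2N}(2B))}\lesssim\e+\NN^2 .$$
This also bounds $\sqrt t\|u\|_{L^\infty}$, and (\ref{boot}) is proved.

Since the solution is smooth, $\NN$ is continuous in $T'$ and tends to $0$ with $T'$. So $\NN\lesssim\e$ if $\e_0$ is small. As $W^{2,2N}\subset W^{1,\infty}$, the bound (\ref{main}) holds for $u^n$. By the continuation criterion, $u^n$ exists on $[0,T)$. Finally, take in (\ref{ug}) a function $g$ equal to a unit vector of $L^2(I)$ times the heat kernel at time $r^2$. Then $\tn g_r\lesssim1$ and $[g]_{2\gamma}\lesssim r^{2\gamma-1}$. This gives (\ref{L}), uniformly in $n$.

\subsubsection*{Passage to the limit}
We first exclude concentration at $t=0$. We may assume $T\ge1$. Let
$$b_k=\lim_{\tau\to0}\ \sup_n\|u^n\|_{L^2((0,\tau)\times Q_k)},\qquad b=\sup_kb_k<\infty .$$
In (\ref{id}), take $g$ supported in $(0,\tau)\times Q_0$ with $\|g\|=1$. Then $\phi=0$ for $t\ge\tau$. Hence $\phi(0)$ is $O(\sqrt\tau)$ in $L^2\cap L^{p'}$, while $\n\phi(0)$ is bounded in $L^2$.

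By (\ref{t1}), the region $|x|>A$ contributes $O(A^{-\gamma}\log A)$ to the pairing of $\n\phi(0)$ with $F^n$ minus its mean on $Q_0$. On bounded sets, the $F^n$ form a precompact family in $L^2$. Hence $\langle m_0^n,\phi(0)\rangle\to0$ as $\tau\to0$, uniformly in $n$ and $g$. By (\ref{t2}), the last term of (\ref{id}) is at most
$$C\e\Big(\max_{|k|\le A}\|u^n\|_{L^2((0,\tau)\times Q_k)}+A^{-\gamma}\Big).$$
Letting $\tau\to0$ and then $A\to\infty$ gives $b_0\le C\e b$. The origin is arbitrary, so $b\le C\e b$, and $b=0$.

By (\ref{main}) and Ascoli's theorem, a subsequence of $u^n$ converges to some $u$, locally uniformly for $t>0$. Since $b=0$, it also converges in $L^2_{loc}([0,T)\times\R^N)$. The flows from time $t$ back to time $s>0$ converge locally uniformly, and between times $s$ and $0$ points move by $O(\sqrt s)$. So the flows from time $t$ back to time $0$ converge locally uniformly to a measure-preserving map $\mathcal Y_t$. It follows that $\rho^n(t)\to\rho_0\circ\mathcal Y_t$ in $L^2_{loc}$. We can now pass to the limit in the equations for $\rho^n$ and $(\rho^n)^2$, in (\ref{weak}), in (\ref{L}) and in (\ref{main}). \eop

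\section{Proof of the uniqueness}\label{s6}
Since the solutions do not decay, we must first justify the use of (\ref{dual}).

\begin{lemma}\label{lcut}
Let $\rho$ be as in Section \ref{s3}, and let $w\in\U$ be divergence-free and satisfy (\ref{L}) with $T'=1$. Suppose that
$$\Big|\iint w\cdot(\rho\phi_t+\D\phi)\Big|\le M\|\phi\|_\T$$
for all divergence-free $\phi\in E$ with bounded support and $\phi(1)=0$. Then $\|w\|_{L^2(I\times Q_0)}\lesssim M$.
\end{lemma}
\pf Let $\phi$ solve (\ref{dual}), where $g$ is supported in $I\times Q_0$ and $\|g\|=1$. Write $\phi=\dv\Psi$ with $\Psi=\D^{-1}\curl\phi$. By (\ref{d1}) and the weighted Calder\'on--Zygmund estimates, $\tn{(\n\Psi_t,\n^2\Psi)}_1\lesssim1$.

Let $\chi_R=\chi(\cdot/R)$ be a cut-off equal to $1$ on $B(0,R)$ and supported in $B(0,2R)$. Let $\Psi_R(t)$ and $q_R(t)$ be the means of $\Psi$ and $q$ on $\{R<|x|<2R\}$. The field
$$\phi^R=\dv\big(\chi_R(\Psi-\Psi_R)\big)=\chi_R\phi+e$$
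is divergence-free, since $\Psi$ is antisymmetric. By Poincar\'e's inequality, both $v=e_t$ and $v=(q-q_R)\n\chi_R$ satisfy $\|v\|+R\|\n v\|\lesssim R^{\delta-N/2}$. Also $\|\n^2e\|\lesssim R^{\delta-1-N/2}$. The commutators of $\chi_R$ with $P$ and with derivatives are $O(1/R)$ and are supported where $|x|\sim R$. With (\ref{osc}), we get $\|\phi^R\|_\T\lesssim1+R^{\gamma+\delta-\theta}\lesssim1$. Moreover
$$-\iint w\cdot(\rho\phi^R_t+\D\phi^R)=\iint w\cdot g+\iint w\cdot f+O(R^{\delta-1}),$$
where $f=(q-q_R)\n\chi_R-\rho e_t$. It remains to show that $\iint w\cdot f\to0$.

We claim that
$$\|\tau_hf\|_{\W_0}\lesssim R^\delta\min(1,\langle h\rangle/R)^\theta .$$
This is clear for $|h|>R$, and for the first term of $f$. In the second term we may replace $e_t$ by $Pe_t$, at the cost $O(R^{\delta-1})$. We then use $\|Pe_t\|_{L^2(I;L^\infty(Q_k))}\lesssim|e_t|_k$, the Cauchy--Schwarz inequality in $k$, and the bound
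$$\sum_{|k|\lesssim R}\sup_t\|\tau_h\rho(t)\|_{L^2(Q_k)}^2\lesssim R^N(\langle h\rangle/R)^{2\theta},$$
which follows from (H1) and (\ref{osc}). The claim gives $\|(1-e^{s^2\D})f\|_{\W_0}\lesssim R^\delta\min(1,s/R)^\theta$ for $s\ge1$. By (\ref{L}),
$$\iint w\cdot f=\iint w\cdot(1-e^\D)f+\sum_{j\ge0}\iint e^{4^j\D}w\cdot(1-e^{3\cdot4^j\D})f ,$$
and this is at most $C_wR^\delta\sum_{j\geq0}2^{-j\sigma}\min(1,2^j/R)^\theta\le C_wR^{\delta-\sigma}$, which tends to $0$. \eop

\begin{proposition}\label{puniq}
There is $\e_2>0$ such that the following holds if $\e_0$ is small enough. Let $T=1$, and let $(\rho,u)$ be the solution of Section \ref{s5}. Every weak solution $(\tilde\rho,\tilde u)$ with the same data which satisfies (\ref{L}) and $\|\tilde u\|_Y\le\e_2$ is equal to $(\rho,u)$.
\end{proposition}
\pf Let $w=\tilde u-u$, $\varrho=\tilde\rho-\rho$ and $D=\p_t+u\cdot\n$. For $\phi$ as in Lemma \ref{lcut}, equation (\ref{weak}) and a density argument give
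$$-\iint w\cdot(\tilde\rho\phi_t+\D\phi)=\iint\tilde\rho(\tilde u\otimes w+w\otimes u):\n\phi+\mathcal E(\phi),\qquad\mathcal E(\phi)=\iint\varrho\,u\cdot D\phi .$$
By (\ref{t2}), the first term on the right is $\lesssim(\e_0+\e_2)\|w\|_\U\|\phi\|_\T$. We claim that
\begin{equation}\label{E}
|\mathcal E(\phi)|\lesssim\e_0\|w\|_\U\|\phi\|_\T .
\end{equation}
Write $\phi=P\phi+\sum\eta_k\psi$ with $\psi=(1-P)\phi$.

\emph{Low frequencies.} By (\ref{main}),
\begin{align*}
t\|\n(\eta_ku\cdot P\phi_t)\|_{L^\infty}&\lesssim\e_0\|\phi_t(t)\|_{L^2(B_k)},\\
t\|\n(\eta_ku\otimes u:\n P\phi)\|_{L^2}&\lesssim\e_0\|u(t)\|_{L^2(B_k)}\|\n P\phi(t)\|_{W^{1,\infty}(B_k)}.
\end{align*}
We apply the bound with $o_k$ in (\ref{dr}) to the first function, and the other bound to the second. Summing over $k$ with (\ref{t1}) shows that $|\mathcal E(P\phi)|\lesssim\e_0\|w\|_\U\|\phi\|_\T$.

\emph{High frequencies.} Let $f=\eta_k\psi$. Let $\tilde\eta_k$ be a cut-off supported in $B(k,2N)$ and equal to $1$ on $B(k,N)$. Put $f^a=(1-t)\tilde\eta_ke^{t\D}f(0)$ and $f^b=f-f^a$. By (\ref{main}),
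$$t|\n(u\cdot Df^a)|\lesssim\e_0\big(|f^a_t|+\sqrt t\,|\n f^a_t|+|u||\n f^a|+|\n^2f^a|\big).$$
So (\ref{dr}) and Lemma \ref{lE} give $|\mathcal E(f^a)|\lesssim\e_0\|w\|_\U\|f\|_E$.

The function $f^b$ vanishes at $t=0$ and $t=1$, and $\|f^b(t)\|_{L^2}=o(\sqrt t)$ as $t\to0$. We may therefore test (\ref{eqr}) with $u\cdot f^b$ without boundary terms. This yields
$$\mathcal E(f^b)=-\iint\tilde\rho w\cdot\n(u\cdot f^b)-\iint\varrho\,\dot u\cdot f^b .$$
By (\ref{main}) again,
$$|\n(u\cdot f^b)|+t|\n(\dot u\cdot f^b)|\lesssim\e_0\big(|f^b|/t+|\n f^b|/\sqrt t\big).$$
So (\ref{dr}) and Lemma \ref{lE} give $|\mathcal E(f^b)|\lesssim\e_0\|w\|_\U\|f\|_E$. Summing over $k$ with (\ref{t1}) proves (\ref{E}).

By Lemma \ref{lT}, we can apply Lemma \ref{lcut} with the density $\tilde\rho$. The origin being arbitrary, we obtain $\|w\|_\U\le C(\e_0+\e_2)\|w\|_\U$. Hence $w=0$, and $\varrho=0$ by (\ref{dr}). \eop

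By Lemma \ref{lE}, we can choose $\e_1$ such that $\|v\|_{X_1}\le\e_1$ implies $\|v\|_Y\le\e_2$. We then decrease $\e_0$ so that $C\e_0\le\e_1$ in (\ref{main}). Applying Proposition \ref{puniq} to each finite interval, after rescaling, completes the proof of Theorem \ref{th1}.

\section{Proof of Theorems \ref{th2} and \ref{th3}}\label{s7}
\subsection{Proof of Theorem \ref{th2}}
The spaces $\dot B^{N/p_1}_{p_1,r_1}$ increase with $p_1$. For $p_1>N$, the norm of a bounded function in this space is equivalent to the $\ell^{r_1}(\mathbb Z)$ norm of
$$\omega_j=2^{jN/p_1}\sup_{|h|\le2^{-j}}\|\tau_h\rho_0\|_{L^{p_1}}.$$
By H\"older's inequality, (H1) then holds with $\theta=N/p_1$.

In case (b), $\theta$ can thus be taken arbitrarily close to $1$, and the De Giorgi exponent satisfies $\alpha+\theta>1$.

In case (a), we may assume $p_1>N$. The $L^2$ mean oscillation of $\rho_0$ on balls of radius $2^{-j}$ is $\lesssim\omega_{j-1}$. It is therefore as small as we wish, except at finitely many dyadic scales. Constants satisfy (H2) with $\alpha=1$, so Lemma \ref{lcomp} gives (H2) for every $\alpha<1$.

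In case (c), the set $\{\tau_h\rho_0\ne0\}$ meets a ball of radius $R\ge|h|$ in a set of measure $O(|h|R^{N-1})$. So (H1) holds with $\theta=\frac12$. On very large balls, $\rho_0$ is close in mean to a constant. On very small balls, it is uniformly close in mean to a density $\rho'$ which is constant on each side of a hyperplane. Such a $\rho'$ satisfies (H2) with $\alpha=1$. Indeed, the tangential derivatives of $q$ solve the same equation, the normal flux $v$ solves $\dv(\rho'\n v)=0$, and both are locally bounded by their $L^2$ means. Lemma \ref{lcomp} again gives every $\alpha<1$.

Finally, let $p_1<N$ and $u_0\in BMO^{-1}\subset\dot B^{-1}_{\infty,\infty}$. Use Bony's decomposition $\rho_0u_0=T_{\rho_0}u_0+T_{u_0}\rho_0+R(\rho_0,u_0)$. The first term is bounded in $BMO^{-1}=\dot F^{-1}_{\infty,2}$ because $\rho_0\in L^\infty$. Since $N/p_1-1>0$, the other two are bounded in $\dot B^{N/p_1-1}_{p_1,\infty}$, which embeds in $BMO^{-1}$ \cite{KT}. \eop

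\subsection{Proof of Theorem \ref{th3}}
By the composition estimates \cite[Ch.~2]{BCD}, $\rho_0-1\in B^{N/p_1}_{p_1,r_1}$, so Theorem \ref{th2}(a) applies. Increasing $p_1$ and $p_2$ if necessary, we may assume $\frac1N<\frac1{p_3}:=\frac1{p_1}+\frac1{p_2}\le1$. The two paraproducts and the remainder of $(\rho_0-1)u_0$ belong to $B^{N/p_i-1}_{p_i,r_2}$, with $i=2,1,3$ respectively. Hence $m_0\in B^{N/p-1}_{p,r_2}$ for any fixed $p>\max(N,p_1,p_2)$. Its low frequencies lie in $L^p$. Since $r_2<\infty$, its high frequencies are as small as we wish in $\dot B^{N/p-1}_{p,\infty}\subset BMO^{-1}$. Thus $[m_0]_T\to0$ as $T\to0$.

Now let $u$ satisfy (\ref{CL}). Condition (\ref{L}) holds because $u\in L^\infty(B^{N/p-1}_{p,\infty})$ and $\sigma<N/p$. For $p\le s\le\infty$, define $q_s$ by $2/q_s=1-N/s$. Let $\D_j$, $j\ge-1$, be the dyadic blocks, and set
$$M_T=\sup_j\ \max_{q\in\{1,q_p\}}2^{j(N/p-1+2/q)}\|\D_ju\|_{L^q(0,T;L^p)}.$$
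Since $r_2<\infty$, we have $M_T\to0$ as $T\to0$. For $s>p$ and $q\in\{1,q_p\}$, Bernstein's inequality gives
$$\|\D_ju\|_{L^q(0,T;L^s)}\lesssim M_T2^{2j(1/q_s-1/q)}.$$
As $1<q_s<q_p$, real interpolation yields $\|u\|_{L^{q_s,\infty}(0,T;L^s)}\lesssim M_T$. These norms are scale invariant, so we rescale to $T=1$. The case $s=\infty$ bounds $\|u\|_{L^1(I;L^\infty)}$. The case $s=2p$ bounds $\|u\|_\M$, by H\"older's inequality in Lorentz spaces. Indeed, for $f\in E$,
$$\n f\in H^{1/q_s}(I;H^{N/s})\subset L^{q^*,2}(I;L^{s^*}),\qquad\tfrac1{q^*}=\tfrac12-\tfrac1{q_s},\quad\tfrac1{s^*}=\tfrac12-\tfrac1s .$$
So Proposition \ref{puniq} applies for small $T$.

In the class of \cite{Ha}, $a$ and $u$ are continuous in time with values in $B^{N/p_1+\e/2}_{p_1,\infty}\subset B^{N/p_1}_{p_1,1}$ and $B^{N/p_2-1}_{p_2,r_2}$. The argument can therefore be restarted at any time up to which two solutions agree. \eop

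\section{Proof of Theorem \ref{th4}}\label{s8}
In this section, constants depend on the construction but not on $j$. Choose $\theta'$ and $\delta$ with $\theta<\theta'<\delta<\min(2\theta',1-\alpha)$, and put $\bar\alpha=1-\delta>\alpha$.

\subsubsection*{The density}
There is a smooth $b>0$ on the unit sphere such that the first nonzero eigenvalue of $-b^{-1}\dv_{S}(b\n_{S})$ is $\bar\alpha(\bar\alpha+N-2)$. Indeed, this eigenvalue depends continuously on $b$, equals $N-1$ for $b=1$, and tends to $0$ as $b$ becomes small near the equator. Let $Y$ be a corresponding eigenfunction, and extend $b$ and $Y$ homogeneously of degree $0$.

The density $1/b$ satisfies (H2) with exponent $\bar\alpha$. For balls centred at $0$, this follows by expanding in eigenfunctions. For balls $B(x,r)$ with $r\gtrsim|x|$, we compare with centred balls. At scales $r\ll|x|$ we use the interior Lipschitz estimate, since $|\n b|\lesssim1/|x|$.

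The function $G=|x|^{2-N-\bar\alpha}Y$ solves $\dv(b\n G)=0$ away from $0$. The field $b\n G$ is homogeneous of degree $\delta-N$ and has zero flux through spheres, because $\int bY=0$. So there is a smooth divergence-free field $\Phi$ on $\R^N$ equal to $b\n G$ for $|x|\ge1$. Let $\Phi'=\Phi-\Phi^1e_1$. It does not vanish identically on $\{|x|>1\}$, since $G$ is not a function of $x_1$ alone. Choose $\chi\in C_c^\infty(\{1<|x|<2\})$ with $\chi\Phi'\not\equiv0$, and a smooth $\rho_*>0$ equal to $1/b$ for $|x|\ge1$. Set
$$R_j=2^{2^j},\qquad A(x)=\sum_{j\ge1}R_j^{-\theta'}\chi(x/R_j),\qquad\rho_0=\rho_*+A\cos x_1,$$
with $\chi$ so small that $\inf\rho_0>0$.

We have $|\tau_h\rho_0(x)|\lesssim\min(1,|h|/|x|)^{\theta'}$. This gives (H1), because $2\theta'<N$. It also gives $\|\tau_h\rho_0\|_{L^{N/\theta}}\lesssim|h|^\theta$, because $\theta'>\theta$. Finally, $\rho_0$ is close in mean to $1/b$ on all large balls, and to a constant on all small balls. So (H2) follows from Lemma \ref{lcomp}.

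\subsubsection*{The test function and the data}
Let $V=-A\Phi'(1-e^{-(T-t)/\rho_*})$, so that $V(T)=0$ and $-\rho_*V_t+V=-A\Phi'$. Define the divergence-free fields
$$\Psi=\p_1(V\sin x_1)-e_1\dv(V\sin x_1),\qquad\phi=(T-t)\Phi+\Psi .$$
As $V^1=0$, the field $\Psi-V\cos x_1$ and its derivatives are $O(\jx^{\delta-N-1})$. Up to errors $O(\jx^{\delta-N-1}+\jx^{\delta-2\theta'-N})$, we thus have
$$-\rho_0\phi_t-\D\phi=\rho_*\Phi+A\Phi^1e_1\cos x_1=\n(\tilde G+A\Phi^1\sin x_1),$$
where $\tilde G$ is smooth and equals $G$ for $|x|\geq1$. The total error $g$ is in $L^\infty(0,T;L^1\cap L^2)$, since $\delta<\min(1,2\theta')$. For a smooth finite energy solution on $[0,T]$, (\ref{weak}) gives
\begin{equation}\label{infl}
\langle m_0,\phi(0)\rangle=\iint u\cdot g-\iint(\rho-\rho_0)u\cdot\phi_t-\iint\rho u\otimes u:\n\phi .
\end{equation}
Take
$$F^j=-j^{-1}R_j^{N+\theta'-\delta}\,{\bf 1}_{\{R_j<|x|<2R_j\}}\n\Psi(0)\in C_c^\infty,\qquad m_0=\dv F^j .$$
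Then $\|F^j\|_{W^{1,\infty}}\lesssim1/j$. Since $\n\Phi\in L^1$, the left-hand side of (\ref{infl}) is at least $cj^{-1}R_j^{\delta-\theta'}-C$ for large $j$. The energy inequality gives $\|u^j\|_{L^\infty(0,T;L^2)}\lesssim j^{-1}R_j^{N/2}$.

\subsubsection*{Conclusion}
Suppose that $\|u^j\|_{X_T}\le M$ along a subsequence. Then $|\iint u^j\cdot g|\le C_M$. Let
$$W(x)=\jx^{\delta-N}\Big(\jx^{-1}+\sum_iR_i^{-\theta'}{\bf 1}_{\{R_i/2<|x|<4R_i\}}\Big).$$
We have $|\n\phi|+\jx^{\delta-N}|\n\rho_0|\lesssim W$ and $|\phi_t|\lesssim\jx^{\delta-N}$. The difference $\rho_0-\rho$ is the integral of $u^j\cdot\n\rho_0$ along the flow, which preserves measure and moves points by at most $2M\sqrt T$. So the last two terms of (\ref{infl}) are bounded by
$$C_M\sum_kW(k)\|u^j\|^2_{L^2((0,T)\times B(k,C_M))}\le C_M\big(R_{j-1}^{\delta-\theta'}+j^{-2}R_j^{\delta-\theta'}\big).$$
Here we used the $X_T$ bound for $|k|\le R_j/2$. For the other $k$, we used the energy bound and $W(k)\lesssim R_j^{\delta-\theta'-N}$. Since $R_j=R_{j-1}^2$, this contradicts (\ref{infl}) for large $j$. \eop

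\section{Appendix: elliptic estimates}
We use Meyers' theorem \cite{Me} in the following form. There is $s=s(N,\Lambda)>2$ such that, if $\rho_0$ satisfies (H0) and $\dv(\rho_0^{-1}\n\zeta)=f$ in a ball $2B$ of radius $2R$, then
$$\Big(\fint_B|\n\zeta|^s\Big)^{2/s}\lesssim\fint_{2B}\big(|\n\zeta|^2+R^2|f|^2\big).$$
Put $\kappa=1-2/s$. By H\"older's inequality, for $|a|\le2\Lambda$,
\begin{equation}\label{mey}
\fint_B|a\n\zeta|^2\lesssim\Big(\fint_B|a|^2\Big)^\kappa\fint_{2B}\big(|\n\zeta|^2+R^2|f|^2\big).
\end{equation}

\begin{lemma}\label{lcomp}
Let $0<\alpha'<\alpha\le1$. There is $\eta=\eta(N,\Lambda,K,\alpha,\alpha')>0$ with the following property. Let $\rho_0$ satisfy (H0). Call a ball $B$ good if $\fint_B|\rho_0-\rho'|^2\le\eta$ for some $\rho'$ satisfying (H0), and (H2) with $(K,\alpha)$. Suppose that for every $x$, at most $n$ of the balls $B(x,2^j)$, $j\in\mathbb Z$, are not good. Then $\rho_0$ satisfies (H2) with exponent $\alpha'$ and a constant depending only on $N,\Lambda,K,\alpha,\alpha',n$.
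\end{lemma}
\pf Let $\dv(\rho_0^{-1}\n q)=0$ and $\mathcal D(r)=\fint_{B(x,r)}|\n q|^2$. Suppose that $B(x,R)$ is good. Let $q'$ solve $\dv(\n q'/\rho')=0$ in $B(x,R/2)$, with the same boundary values as $q$. By the energy estimate and (\ref{mey}), $\fint_{B(x,R/2)}|\n(q-q')|^2\lesssim\eta^\kappa\mathcal D(R)$. So, for $\lambda\le\frac12$,
$$\mathcal D(\lambda R)\le C(K^2\lambda^{2\alpha-2}+\lambda^{-N}\eta^\kappa)\mathcal D(R).$$
We fix a small dyadic $\lambda$, and then $\eta$, so that the factor on the right is at most $\lambda^{2\alpha'-2}$. For any ball we have $\mathcal D(\lambda R)\le\lambda^{-N}\mathcal D(R)$. We now iterate, using this last bound at most $n$ times. \eop

\begin{lemma}\label{lproj}
Assume (H0) and (H2), and let $\omega$ be given by (\ref{om}) with $0<\beta<N-2+2\alpha$. Let $V\in L^2$, and let $J=\rho_0^{-1}\n\zeta\in L^2$ solve $\dv J=\dv V$. Then $\int|J|^2/\omega\lesssim\int|V|^2/\omega$, uniformly in $R_0$ and $n$.
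\end{lemma}
\pf Let $A_0=B(0,R_0)$, $A_i=\{2^{i-1}R_0\le|x|<2^iR_0\}$ for $1\le i\le n$, and $A_{n+1}=\{|x|\ge2^nR_0\}$. On $A_i$ we have $\omega\sim(2^iR_0)^\beta$. Let $J_j$ correspond to $V{\bf 1}_{A_j}$. The energy estimate and (H2) give
$$\|J_j\|_{L^2(A_i)}\lesssim\min\big(1,2^{(i-j)(N-2+2\alpha)/2}\big)\|V\|_{L^2(A_j)}.$$
After multiplication by $2^{(j-i)\beta/2}$, the coefficient decays geometrically in $|i-j|$. Schur's test concludes the proof. \eop

\begin{lemma}\label{lloc}
Assume (H0) and (H1). Let $B$ be a ball of radius $R$, let $J=\rho_0^{-1}\n\zeta$, and set $\mathcal J=\fint_{8B}(|J|^2+R^2|\dv J|^2)$. For $|a|\le2\Lambda$ and $|h|\le R$,
$$\fint_B|aJ|^2\lesssim\Big(\fint_B|a|^2\Big)^\kappa\mathcal J,\qquad\fint_B|\tau_hJ|^2\lesssim(|h|/R)^{2\kappa\theta}\mathcal J .$$
\end{lemma}
\pf The first bound is (\ref{mey}). For the second, take $R=1$ and put $b=\rho_0^{-1}$ and $f=\dv J$. Then
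$$\dv\big(b(\cdot+h)\n\tau_h\zeta\big)=\dv\Big(h\int_0^1f(\cdot+sh)\,ds-\tau_hb\,\n\zeta\Big).$$
By (H1) and (\ref{mey}), $\|\tau_hb\,\n\zeta\|_{L^2(2B)}^2\lesssim|h|^{2\kappa\theta}\mathcal J$. Also $\|\tau_h\zeta\|^2_{L^2(2B)}\lesssim|h|^2\mathcal J$. Caccioppoli's inequality thus gives $\|\n\tau_h\zeta\|_{L^2(B)}^2\lesssim|h|^{2\kappa\theta}\mathcal J$. We conclude by writing $\tau_hJ=b(\cdot+h)\n\tau_h\zeta+\tau_hb\,\n\zeta$. \eop

\begin{thebibliography}{99}
\bibitem{AP} H. ABIDI and M. PAICU. Existence globale pour un fluide inhomog\`ene. \textit{Ann. Inst. Fourier} 57 (2007), 883--917.
\bibitem{AL} M. AVELLANEDA and F.-H. LIN. Compactness methods in the theory of homogenization. \textit{Comm. Pure Appl. Math.} 40 (1987), 803--847.
\bibitem{BCD} H. BAHOURI, J.-Y. CHEMIN and R. DANCHIN. \textit{Fourier Analysis and Nonlinear Partial Differential Equations}. Springer, 2011.
\bibitem{CP} L. CAFFARELLI and I. PERAL. On $W^{1,p}$ estimates for elliptic equations in divergence form. \textit{Comm. Pure Appl. Math.} 51 (1998), 1--21.
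\bibitem{CMP} M. CANNONE, Y. MEYER and F. PLANCHON. Solutions auto-similaires des \'equations de Navier--Stokes. \textit{S\'eminaire \'Equations aux d\'eriv\'ees partielles}, \'Ecole polytechnique, 1993--1994.
\bibitem{Da03} R. DANCHIN. Density-dependent incompressible viscous fluids in critical spaces. \textit{Proc. Roy. Soc. Edinburgh Sect. A} 133 (2003), 1311--1334.
\bibitem{Da06} R. DANCHIN. The inviscid limit for density-dependent incompressible fluids. \textit{Ann. Fac. Sci. Toulouse Math.} 15 (2006), 637--688.
\bibitem{DM} R. DANCHIN and P. B. MUCHA. A Lagrangian approach for the incompressible Navier--Stokes equations with variable density. \textit{Comm. Pure Appl. Math.} 65 (2012), 1458--1480.
\bibitem{DV} R. DANCHIN and I. VASILYEV. Density-dependent incompressible Navier--Stokes equations in critical tent spaces. arXiv:2305.09027.
\bibitem{DW} R. DANCHIN and S. WANG. Global unique solutions for the inhomogeneous Navier--Stokes equation with only bounded density, in critical regularity spaces. arXiv:2201.11011.
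\bibitem{DL} R. J. DiPERNA and P.-L. LIONS. Ordinary differential equations, transport theory and Sobolev spaces. \textit{Invent. Math.} 98 (1989), 511--547.
\bibitem{HSWZ} T. HAO, F. SHAO, D. WEI and Z. ZHANG. Global well-posedness of inhomogeneous Navier--Stokes equations with bounded density. arXiv:2406.19907.
\bibitem{HSWZZ} T. HAO, F. SHAO, D. WEI, P. ZHANG and Z. ZHANG. Global well-posedness and self-similar solution of the inhomogeneous Navier--Stokes system. arXiv:2412.00390.
\bibitem{Ha} B. HASPOT. Local well-posedness results for density-dependent incompressible fluids. arXiv:0902.1982 (theorem numbers refer to the version of February 2009). See also \textit{Ann. Inst. Fourier} 62 (2012), 1717--1763.
\bibitem{Hu} R. HU, Q.-H. NGUYEN, F. SHAO, D. WEI, P. ZHANG and Z. ZHANG. Solutions of the 3D inhomogeneous incompressible Navier--Stokes system with initial velocity in $VMO^{-1}$. arXiv:2606.20207.
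\bibitem{HPZ} J. HUANG, M. PAICU and P. ZHANG. Global wellposedness to incompressible inhomogeneous fluid system with bounded density and non-Lipschitz velocity. arXiv:1212.3917.
\bibitem{KT} H. KOCH and D. TATARU. Well-posedness for the Navier--Stokes equations. \textit{Adv. Math.} 157 (2001), 22--35.
\bibitem{LS} O. LADYZHENSKAYA and V. SOLONNIKOV. The unique solvability of an initial-boundary value problem for viscous incompressible inhomogeneous fluids. \textit{J. Soviet Math.} 9 (1978), 697--749.
\bibitem{Li} P.-L. LIONS. \textit{Mathematical Topics in Fluid Mechanics, Vol. 1}. Oxford University Press, 1996.
\bibitem{LM} P.-L. LIONS and N. MASMOUDI. Uniqueness of mild solutions of the Navier--Stokes system in $L^N$. \textit{Comm. Partial Differential Equations} 26 (2001), 2211--2226.
\bibitem{Me} N. G. MEYERS. An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. \textit{Ann. Scuola Norm. Sup. Pisa} 17 (1963), 189--206.
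\bibitem{PZZ} M. PAICU, P. ZHANG and Z. ZHANG. Global unique solvability of inhomogeneous Navier--Stokes equations with bounded density. \textit{Comm. Partial Differential Equations} 38 (2013), 1208--1234.
\bibitem{St} E. M. STEIN. \textit{Harmonic Analysis}. Princeton University Press, 1993.
\bibitem{Zh} P. ZHANG. Global Fujita--Kato solution of 3-D inhomogeneous incompressible Navier--Stokes system. \textit{Adv. Math.} 363 (2020), 107007.
\end{thebibliography}
\end{document}
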